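\documentclass[11pt]{amsart}
\title{The Orbifold GW/DT Correspondence Beyond Calabi--Yau}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\ii}{\sqrt{-1}}
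\newcommand{\ah}{\hat{\mathsf a}}
\newcommand{\KDT}{\widehat{DT}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\lo}{lo}
\DeclareMathOperator{\hi}{hi}

\newtheorem{dummy}{}[section]
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{proposition}[dummy]{Proposition}
\newtheorem*{theorem1}{Theorem 1}
\newtheorem*{theorem2}{Theorem 2}
\newtheorem*{theorem1'}{Theorem 1'}
\theoremstyle{definition}
\newtheorem{definition}[dummy]{Definition}
\newtheorem{example}[dummy]{Example}
\newtheorem{remark}[dummy]{Remark}

\begin{document}

\begin{abstract}
We prove the equivariant Gromov--Witten/Donaldson--Thomas correspondence for all projective toric $3$-orbifolds with transverse $A$-singularities, with no condition on the canonical bundle. The main step is the Donaldson--Thomas crepant resolution conjecture for these orbifolds, which we prove in equivariant $K$-theory. It rests on an affine Weyl group symmetry of weighted counts of colored plane partitions.
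\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of Results}

Gromov--Witten (GW) theory counts curves in a threefold as maps, and Donaldson--Thomas (DT) theory counts them as ideal sheaves. For every smooth toric threefold $Y$, Maulik, Oblomkov, Okounkov and Pandharipande \cite{MOOP} proved that the reduced equivariant DT series with primary insertions is rational in $q$, and that
\begin{equation}\label{moop}
(-\ii u)^{c}\,GW'_\beta(Y)=(-q)^{-c/2}\,DT'_\beta(Y),\qquad q=-e^{\ii u},\quad c=\textstyle\int_\beta c_1(Y).
\end{equation}

We extend this theorem to orbifolds. Let $\X$ be a projective toric $3$-orbifold with \textit{transverse $A$-singularities}. This means that every chart is $[\C^3/\Z_n]$, for some $n\geq1$, with weights $(1,-1,0)$. Examples are $\PP(1,1,2,2)$ and the product of $\PP^1$ with any projective Gorenstein toric orbifold surface. Let $X$ be the coarse space and $Y\to X$ the toric crepant resolution.

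Fix an effective torus-invariant $1$-cycle $\bd$ on $X$. The ideal sheaves lying over $\bd$ define reduced $K$-theoretic series $\KDT{}'_\bd(\X)$ and $\KDT{}'_\bd(Y)$ (see Section \ref{sec:def} for all definitions). By the McKay correspondence, both are written in the same monomials $\bq^\gamma$. Each singular line of $\X$ supplies an affine root system of classes $\gamma$, whose imaginary root is the class $\delta$ of a point. An \textit{admissible denominator} is a finite product of binomials $1-(-1)^{\chi(\beta)}\xi\,\bq^\beta$, where $\beta$ is a real root and $\xi$ is a monomial in the equivariant parameters. In Section \ref{sec:thm1} we prove the following.

\begin{theorem1}
For every $\bd$ there is an admissible denominator $D$ such that
\[
D\cdot\KDT{}'_\bd(\X)=D\cdot\KDT{}'_\bd(Y),
\]
and such that this series involves only finitely many classes modulo $\Z\delta$.
\end{theorem1}

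Let $DT'_\bd(\X)$ be the corresponding cohomological series. Let $GW'_\bd(\X)$ be the GW series in all genera, with variables $s_1,\dots,s_{n-1}$ for the twisted sectors of each singular line. The fibers of $Y$ over such a line are chains of curves $C_1,\dots,C_{n-1}$. Let $\tau(s)$ be the linear combination of exceptional divisors determined by
\begin{equation}\label{tau}
\tau(s)\cdot C_j=-\frac{2\pi\ii}{n}-\frac1n\sum_{k=1}^{n-1}\zeta^{2jk}(\zeta^k-\zeta^{-k})s_k,\qquad \zeta=e^{\pi\ii/n}.
\end{equation}
In Section \ref{sec:thm2} we deduce the orbifold GW/DT correspondence.

\begin{theorem2}
The series $DT'_\bd(\X)$ is the expansion of a rational function of all its variables. Put $c=\int_\bd c_1(X)$. After the substitutions $\bq^\gamma=q^{\chi(\gamma)}e^{\tau(s)\cdot\gamma}$ and $q=-e^{\ii u}$,
\[
(-\ii u)^{c}\,GW'_\bd(\X)=(-q)^{-c/2}\,DT'_\bd(\X).
\]
\end{theorem2}

The three equivariant parameters are independent in both theorems. A primary insertion of an equivariant class on $X$ multiplies each side by the integral of that class over $\bd$. Summing over the cycles in a curve class therefore gives the correspondence with such insertions, and hence its non-equivariant limit. The reduced series depend only on the charts met by $\bd$, so the theorems also apply to toric open substacks of $\X$.

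\subsection{Context and Motivation}

Bryan, Cadman and Young \cite{BCY} proposed that the GW and DT theories of a hard Lefschetz Calabi--Yau orbifold and of its resolution are all equivalent. Ross proved the loop Murnaghan--Nakayama rule \cite{R1} as the combinatorial input to the one-leg case of this proposal \cite{RZ1}. Two legs were treated in \cite{RZ2}, and toric Calabi--Yau orbifolds with transverse $A$-singularities were settled in \cite{R2,R3}. Beentjes, Calabrese and Rennemo \cite{BeCR} proved the numerical DT crepant resolution conjecture for projective Calabi--Yau orbifolds. They also showed that it must be read as an identity of rational functions, so the denominator in Theorem 1 is to be expected. Brini and Ma \cite{BM} recently treated the product of $\C$ with a surface singularity of type $D$, for the Calabi--Yau torus.

All of these results assume the Calabi--Yau condition, which \eqref{moop} does not. Under that condition a colored plane partition is counted with a sign, and the DT vertex is a combination of loop Schur and skew Schur functions. Without it, each plane partition carries its own rational function, and these formulas are lost. To our knowledge, the only case previously known outside the Calabi--Yau setting is the product geometry $[\C^2/\Z_n]\times\PP^1$, with its relative versions, due to Zhou and Zong \cite{Zh,ZZ}. Its vertices have a single leg. In $K$-theory, Liu \cite{HL} related the crepant resolution problem for that geometry to quasimaps and $3$d mirror symmetry, and Kuhn, Liu and Thimm \cite{KLT} established wall-crossing formulas among the DT, stable pair and Bryan--Steinberg vertices. Theorems 1 and 2 allow all three legs, nontrivial gerbes and arbitrary normal bundles. We do not treat descendants or $\Z_2\times\Z_2$ points.

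Several earlier ideas enter the proof. Passing from the orbifold to its resolution through infinitely many affine Weyl chambers goes back to Nagao's work on Euler characteristics \cite{Na}; a related Weyl symmetry on Calabi--Yau threefolds appears in \cite{BuM}. Gonz\'alez and Woodward \cite{GoW} observed that crepant wall-crossing terms for gauged maps are sums of delta functions. Separating framing weights to prove rationality is a technique of \cite{Ok,Sm}. On the GW side we follow the strategy of \cite{BrCR,R2}, with Iritani's Gamma classes \cite{Ir} used to remove the condition on the weights.

\subsection{Outline of the Proofs}

Along a singular line, a fixed ideal sheaf has a partition as its cross-section. Theorem 1 concerns partitions with empty $n$-core. We introduce unreduced series $\KDT_{\bc,\bd}$ for arbitrary cores $\bc$. The affine symmetric group acts on cores through generators $\mathsf s_i$, and we lift these to isometries $\sigma_i$ of the $K$-group of $\X$.

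\begin{theorem1'}
Suppose that the core along a singular line $B$ has $r$ addable cells and no removable cells of color $i$. There is a power series $\Theta=1+\cdots$ in $q_i=\bq^{\alpha_i}$, independent of $\bd$, and a finite product $D$ of binomials $1-(-1)^r\xi q_i$, such that
\[
D\cdot\KDT_{\bc,\bd}/\Theta=D\cdot\sigma_i^{-1}\KDT_{\mathsf s_i\bc,\bd}.
\]
If $r$ is at least the multiplicity of $B$ in $\bd$, we may take $D=1$.
\end{theorem1'}

To prove this we freeze every box whose color is not $i$. What remains is a sum over quotients of a sheaf on $\PP^1$, defined in Section \ref{sec:master}. Sections \ref{sec:one}--\ref{sec:three} prove a reflection identity for that sum, first at a single point, then for vector bundles, and then for sheaves with torsion. It is essential that the denominator does not depend on the frozen boxes. Theorem 1' follows in Section \ref{sec:prime}. In Section \ref{sec:large} we apply it repeatedly and show that ideals with very large cores are ideals on $Y$.

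Theorem 2 follows from Theorem 1, equation \eqref{moop}, and a comparison of the GW localization formulas of $\X$ and $Y$.

\section{Definitions and Notation}\label{sec:def}

Let $\T$ be the torus of $\X$. A \textit{monomial} is a rational power of a character of $\T$, and coefficients lie in the field generated by the monomials. We identify representations with their characters and write a bar for the dual. For a virtual representation $V=\sum_wm_ww$ with no trivial weight, put
\[
\ah(V):=\prod_w(w^{1/2}-w^{-1/2})^{-m_w}.
\]
The symbol $\chi(-,-)$ denotes the equivariant Euler form. As usual, $(x;t)_m=(x;t)_\infty/(xt^m;t)_\infty$ for $m\in\Z$.

\subsection{Colored Plane Partitions}

The stacky locus of $\X$ is a disjoint union of \textit{singular lines} $B$, each a $\Z_n$-gerbe over $\PP^1$ joining two fixed points. We usually omit $B$ from the notation. A neighborhood of $B$ is the total space of its normal bundle $N_1\oplus N_2$. The bundle $\cL=N_1\otimes N_2$ descends to $\PP^1$, and we call its degree $\ell$. The Calabi--Yau condition would force $\ell=-2$.

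A \textit{fixed ideal} is a $\T$-invariant ideal sheaf of a substack of dimension at most one. Take coordinates $x_1,x_2,x_3$ at one end of $B$, with $x_3$ along $B$. In this chart a fixed ideal is spanned by the monomials $x_1^ax_2^bx_3^j$ with $j\geq\pi(a,b)$, where $\pi:\N^2\to\N\cup\{\infty\}$ is weakly decreasing. The cell $(a,b)$ has \textit{color} $b-a$ modulo $n$. The partition $\{\pi=\infty\}$ is the \textit{leg} along $B$, and it is the same at both ends.

We use the following standard facts \cite{JK}. A partition is determined by its $n$-core and its $n$-quotient. The latter is an $n$-tuple of partitions, whose total size is the \textit{weight}. The core and the weight together carry the same information as the numbers of cells of each color. Let $r_i$ be the number of addable cells of color $i$ minus the number of removable ones. The numbers $r_i$ depend only on the core, and they determine it. Removing a cell of color $i$ lowers the weight by $r_i+1$. The generator $\mathsf s_i$ adds all addable cells and deletes all removable cells of color $i$, and it preserves the weight.

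\begin{definition}
A fixed ideal of $\X$ has \textit{type} $(\bc,\bd)$ if $\bc$ lists the cores of its legs along the singular lines, and $\bd$ lists the weights of these legs and the multiplicities along all other invariant lines. We write $\cP_\bc$ for the largest ideal of type $(\bc,0)$, the ideal of the cylinders over the cores. A fixed ideal of $Y$ has \textit{degree} $\bd$ if its cycle pushes forward to $\bd$.
\end{definition}

\subsection{The McKay Correspondence}

The universal cluster defines an equivariant equivalence $\Phi:D^b(Y)\to D^b(\X)$ which is linear over $X$ and sends $\cO_Y$ to $\cO_\X$ \cite{BKR,CT}. We use it to identify the numerical Grothendieck groups. Let $\Lambda$ be the subgroup spanned by sheaves of dimension at most one on $Y$. For $\gamma\in\Lambda$ and a divisor $H$ on $Y$, we write $H\cdot\gamma$ for the intersection of $H$ with the underlying curve class.

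Let $\alpha_i$ be the class of a skyscraper sheaf of color $i$ on $B$, so that $\delta=\sum_i\alpha_i$. We number the exceptional divisors $E_i$ and their fibers $C_i$ so that $\alpha_i=[\cO_{C_i}(-1)]$ for $i\neq0$. The \textit{real roots} are the classes
\[
\beta=\pm(\alpha_i+\dots+\alpha_j)+k\delta,\qquad 1\leq i\leq j<n,\quad k\in\Z,
\]
and $\chi(\beta)=k$. Let $R$ be the ring of series supported in finitely many translates of the cone spanned by $\delta$ and all the $\alpha_i$.

\subsection{Generating Functions}

As in \cite{NO}, choose equivariant line bundles $K_1,K_2$ on $X$ with $K_1\otimes K_2=K_X$. For equivariant classes $\cP$ and $I$ on $\X$ or $Y$, put
\begin{equation}\label{weight}
w_\cP(I):=\ah\big(\chi(\cO,\cO)-\chi(I,I)\big)\cdot\det\chi\big(\cP,(\cP-I)\otimes(K_1-K_2)\big)^{1/2}.
\end{equation}
If $I$ is a fixed ideal, the argument of $\ah$ is its virtual tangent space. This is a sum of invariant parts of the vertex and edge characters of \cite{MNOP}, and it has no trivial weight. The quantity $w_\cO(I)$ is the localization weight of the Nekrasov--Okounkov symmetrized virtual structure sheaf.

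\begin{definition}
We put
\[
\KDT_{\bc,\bd}:=\sum_{I\text{ of type }(\bc,\bd)}w_{\cP_\bc}(I)\,\bq^{[\cP_\bc]-[I]}\in R,\qquad
\KDT_\bd(Y):=\sum_{I\text{ of degree }\bd}w_\cO(I)\,\bq^{[\cO/I]}.
\]
The reduced series are $\KDT{}'_\bd(\X):=\KDT_{\emptyset,\bd}/\KDT_{\emptyset,0}$ and $\KDT{}'_\bd(Y):=\KDT_\bd(Y)/\KDT_0(Y)$. The cohomological series $DT'_\bd$ are defined in the same way, with $w_\cO(I)$ replaced by the inverse Euler class of the virtual tangent space.
\end{definition}

The ideals with $\bc=\emptyset$ are the multi-regular ideals of \cite{BCY}. Note that $\KDT_0(Y)$ counts all exceptional curves.

\begin{definition}
The series $GW'_\bd(\X)$ is the total virtual localization contribution of the fixed stable maps with image cycle $\bd$ in $X$. The domain may be disconnected, but no connected component is contracted in $X$. Maps are weighted by $u^{2g-2}$ and carry any number $m$ of insertions of $\sum s_k\mathbf 1_k$, divided by $m!$. Here $\mathbf 1_k$ is the fundamental class of the sector with age $k/n$ on $N_1$. The series $GW'_\bd(Y)$ is defined in the same way, with insertions of a combination $\tau$ of exceptional divisors.
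\end{definition}

\section{Proof of Theorem 1}\label{sec:thm1}

\subsection{Master Generating Function}\label{sec:master}

We work on $\PP^1$. Let $t$ be the character of the coordinate at $0$, and write $\cA_0,\cA_\infty$ for the restrictions of a class $\cA$ to the fixed points. Then
\begin{equation}\label{loc}
\chi(\cA,\cB)=\frac{\bar\cA_0\cB_0}{1-t}+\frac{\bar\cA_\infty\cB_\infty}{1-t^{-1}}.
\end{equation}
Fix the following data.
\begin{enumerate}[(i)]
\item A line bundle $\cL$ of degree $\ell$, with $h=\cL_0$ multiplicatively independent of $t$.
\item A sheaf $\cF=\bigoplus_cv_c\cF_c$ of rank $N$. Each $\cF_c=\cA_c/\cB_c$ is the quotient of an equivariant line bundle by an invariant subsheaf, possibly zero. The $v_c$ are independent characters of an auxiliary torus.
\item A class $\cG$ of rank $0$ with $\deg\cG\equiv N\ell\pmod 2$.
\end{enumerate}
For a class $\cV$, with $\cK=\cF-\cV$, define
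\[
T(\cF,\cV):=\chi(\cK,\cV)+\chi(\cV,\cK\cL),\qquad
\mu(\cV):=q^{\deg\cV}\,\ah\big(T(\cF,\cV)\big)\det\chi(\cV\cG)^{1/2}.
\]
Bilinearity gives
\begin{equation}\label{sym}
T(\cF,\cK\cL)=T(\cF,\cF-\cK).
\end{equation}
Let $\cK=\bigoplus v_c\cK_c$ run over the invariant subsheaves of $\cF$, and put
\[
Z_k^+:=\sum_{\rk\cK=N-k}\mu(\cF/\cK),\qquad Z_k^-:=\sum_{\rk\cK=k}\mu(\cK\cL).
\]
These are Laurent series in $q$ and in $q^{-1}$, respectively.

Set $(t_0,h_0)=(t,h)$ and $(t_\infty,h_\infty)=(t^{-1},ht^\ell)$. For $p\in\{0,\infty\}$ put
\[
\kappa_p=h_p/t_p,\quad \eta_p=-\kappa_p^{1/2},\quad g_p=(\det\cG_p)^{1/2},\quad
\varphi_p(q)=\sum_{m\geq0}\frac{(h_p;t_p)_m}{(t_p;t_p)_m}\Big(\frac q{\eta_p}\Big)^m,
\]
and define
\[
\Theta_r:=\prod_{j=1}^r\varphi_0(\eta_0^{r+1-2j}g_0q)\,\varphi_\infty(\eta_\infty^{r+1-2j}g_\infty q).
\]

\begin{proposition}\label{master}
Suppose $r=N-2k\geq0$. There is a product $D$ of binomials $1-(-1)^N\xi q$, depending only on $N,k,\cL,\cG$, such that
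\[
D\cdot Z_k^+/\Theta_r=D\cdot Z_k^-.
\]
If $k=0$, we may take $D=1$.
\end{proposition}

\begin{example}
If $\cF$ is a vector bundle and $k=0$, then $Z_0^-=1$, and the proposition evaluates the sum over all torsion quotients of $\cF$ as $\Theta_N$. If $\cF$ is torsion, it says that exchanging subsheaves with quotients preserves the total weight. This is a weighted analogue of the Bender--Knuth involution.
\end{example}

\subsection{Reflections: Round One}\label{sec:one}

We first work at one fixed point $p$ and omit the subscript on $t,h,\kappa,\eta,\varphi$. Add to $\cV$ a torsion class at $p$ with character $V$. By \eqref{loc}, this changes $T(\cF,\cV)$ by $P-\kappa\bar P$, where
\begin{equation}\label{half}
P=\bar WV-(1-t^{-1})V\bar V,\qquad W=\cK_p-\cV_p/h.
\end{equation}
Torsion classes at different points do not interact. Note that
\begin{equation}\label{pair}
\ah(w-\kappa/w)=\eta\,\frac{1-w/\kappa}{1-w}.
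\end{equation}
Let $W=\sum_{i=1}^{k+r}a_i-\sum_{j=1}^kb_j$ with generic $a_i,b_j$. Define $H^\pm(q):=\sum_mq^{|m|}\,\ah(P-\kappa\bar P)$, where $m$ runs over tuples of nonnegative integers and $V$ is, respectively,
\[
V^+=\sum_ia_i(1+t+\dots+t^{m_i-1}),\qquad V^-=\sum_jhb_j(t^{-1}+\dots+t^{-m_j}).
\]

\begin{lemma}\label{local}
$H^+(q)=H^-(q)\prod_{j=1}^r\varphi(\eta^{r+1-2j}q)$.
\end{lemma}

\begin{proof}
By \eqref{pair}, the summand of $H^+$ is
\begin{equation}\label{lsw}
(\eta^rq)^{|m|}\prod_{i,j}\frac{(\kappa^{-1}t^{-m_j}a_i/a_j;t)_{m_i}}{(t^{-m_j}a_i/a_j;t)_{m_i}}\prod_{i,j}\frac{(a_i/b_j;t)_{m_i}}{(\kappa^{-1}a_i/b_j;t)_{m_i}}.
\end{equation}
The character $P-\kappa\bar P$ is unchanged if we replace the term $\bar WV$ in $P$ by $-\kappa W\bar V$. Doing so shows that the summand of $H^-$ is \eqref{lsw} with the alphabets $(a_i)$ and $(b_j^{-1})$ exchanged and $r$ negated.

For $r=0$, the claim is that the sum of \eqref{lsw} is invariant under this exchange. This is a known multiple basic hypergeometric transformation \cite{LSW,HLNR}; it is stated in this form in \cite{BDKK}. For $r>0$, adjoin a variable $b_0$ and let $b_0\to\infty$. By \eqref{lsw}, the enlarged series tend to $H^+(q/\eta)$ and $H^-(q/\eta)\varphi(\eta^{-r}q)$. The lemma follows by induction on $r$.
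\end{proof}

We now return to $\PP^1$ and treat a single line bundle $\cA$. In the next lemma, $\cU$ runs over equivariant line bundles and the inclusions are equivariant.

\begin{lemma}\label{abelian}
Let $e\in\Z+\ell/2$. The sums of $q^{\deg\cU}\,\cU_0^{\,e}\,\ah(T(\cA,\cU))$ over $\cU\supset\cA$ and over $\cU\subset\cA\cL$ are the expansions at $0$ and at $\infty$ of the same rational function
\[
q^{\deg\cA}\cA_0^e\,f_e(q),\qquad f_e(q):=\frac{(-h^{1/2}t^{1/2-e}q;t)_{e+\ell/2}}{(-h^{-1/2}t^{1/2-e}q;t)_{e-\ell/2}}.
\]
\end{lemma}

\begin{proof}
Divide by $q^{\deg\cA}\cA_0^e$. By \eqref{sym} and the one-variable case of \eqref{lsw}, the two sums become
\[
\varphi_0(t^{-e}q)\varphi_\infty(q)\qquad\text{and}\qquad h^eq^\ell\varphi_0(t^e/q)\varphi_\infty(1/q).
\]
The $q$-binomial theorem gives
\[
\varphi_0(q)=\frac{(-t^{1/2}h^{1/2}q;t)_\infty}{(-t^{1/2}h^{-1/2}q;t)_\infty},\qquad
\varphi_\infty(q)=\frac{(-t^{1/2}h_\infty^{-1/2}q;t)_\infty}{(-t^{1/2}h_\infty^{1/2}q;t)_\infty}.
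\]
The sums are therefore $f_e(q)$ and $h^eq^\ell f_{-e}(1/q)$. These agree because
\[
(t/x;t)_{-m}^{-1}=(-x)^{-m}t^{-m(m-1)/2}(x;t)_m.\qedhere
\]
\end{proof}

Call a value of $q$ \textit{special} if it is $(-1)^N$ times an element of the group generated by $t^{1/2}$, $h^{1/2}$ and $g_\infty$. We have $\eta_\infty/\eta_0=t^{(\ell+2)/2}$ and $g_\infty/g_0=t^{\deg\cG/2}$. Condition (iii) then shows that $\Theta_r$ is a product of rescaled functions $f_e$. Hence $\Theta_r$ is rational, with special zeros and poles.

\subsection{Reflections: Round Two}\label{sec:two}

We reduce to Lemma \ref{abelian} by separating the weights $v_c$. Consider classes $\cV=\sum v_c\cV_c$ in which some summands of rank one are \textit{moving} and all others are fixed. A summand is moving if $\cV_c=\cU_c$ or $\cV_c=\cF_c-\cU_c$ for a variable line bundle $\cU_c$. Order the summands and treat $v_{c'}/v_c$ as small for $c<c'$.

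\begin{lemma}\label{separate}
The weight $\mu(\cV)$ is a monomial in the $v_c^{1/2}$ and $q$, times a power series in the small ratios. Each coefficient of this series is a finite linear combination of products
\[
\prod_{c\text{ moving}}\big((-1)^{N-1}\xi_cq\big)^{\deg\cV_c}\;\cU_{c,0}^{\,e_c}\;\ah\big(T(\cF_c,\cV_c)\big).
\]
Here $e_c\in\Z+\ell/2$, and $\xi_c$ lies in the group generated by $t^{1/2},h^{1/2},g_\infty$. Neither the monomial nor the linear combinations depend on the $\cU_c$.
\end{lemma}

\begin{proof}
Put $T_{cc'}=\chi(\cK_c,\cV_{c'})+\chi(\cV_c,\cK_{c'}\cL)$, so that $T(\cF,\cV)=\sum_{c,c'}(v_{c'}/v_c)T_{cc'}$. With $v=v_{c'}/v_c$, the pair $c<c'$ contributes
\[
(-1)^{\rk T_{cc'}}\,v^{(\rk T_{cc'}+\rk T_{c'c})/2}\Big(\frac{\det T_{cc'}}{\det T_{c'c}}\Big)^{1/2}\sum_{j\geq0}v^j\operatorname{Sym}^j(T_{cc'}+\bar T_{c'c}).
\]
By Riemann--Roch, the leading exponent of $v$ does not depend on degrees. By \eqref{loc}, each symmetric power is a Laurent polynomial in the weights $\cU_{c,0}$ and $\cU_{c,\infty}=\cU_{c,0}t^{\deg\cU_c}$. For any line bundle $\cU$ we have $\det\chi(\cU)=(\cU_0\,\cU_\infty)^{(\deg\cU+1)/2}$. Thus, up to factors independent of $\cU$,
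\[
\frac{\det\chi(\cU)}{\det\chi(\cU^{-1}\cL)}=\cU_0^{\,\ell+2}\kappa_\infty^{\deg\cU},\qquad
\det\chi(\cU\cG)=\cU_0^{\deg\cG}g_\infty^{2\deg\cU}.
\]
Fix a moving summand $c$. Each of the other $N-1$ summands of rank one contributes $\pm(\ell+2)/2$ to $e_c$ and a sign $(-1)^{\deg\cV_c}$. Torsion summands contribute neither. The twist by $\cG$ contributes $\pm\deg\cG/2$ to $e_c$. Condition (iii) now gives $e_c\in\Z+\ell/2$.
\end{proof}

\begin{lemma}\label{bundle}
If $\cF$ is a vector bundle, then $Z_k^+/\Theta_r$ and $Z_k^-$ are expansions of one rational function of $q$, whose finite nonzero poles are special.
\end{lemma}

\begin{proof}
We first control the dependence on the $v_c$. Consider pairs consisting of a subsheaf $\cK\subset\cF$, of rank $N-k$ and fixed degree, and a map $\cV=\cF/\cK\to\cK\cL$. These are twisted quasimaps to the cotangent bundle of a Grassmannian. Their moduli space has a perfect obstruction theory with virtual tangent space $T(\cF,\cV)$ \cite{CKM,Ok}. It is closed in the product of a Quot scheme with $H^0(\mathcal End\,\cF\otimes\cL)$, so it is proper over that vector space. Its fixed points are the invariant subsheaves, with the zero map.

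The line bundle $\det T(\cF,\cV)^{-1}\otimes\det\chi(\cV\cG)$ has a square root. Indeed, up to characters, Serre duality gives
\[
\det T(\cF,\cV)=\det\chi(\cK,\cV)^2\otimes(\det\cV_0)^{-N(\ell+2)},
\]
while $\det\chi(\cV\cG)=(\det\cV_0)^{\deg\cG}$, and (iii) applies. By virtual localization, each coefficient of $Z_k^+$ is the Euler characteristic of the virtual structure sheaf twisted by this square root. Let $\Delta=\prod(1-w^{-1})$, the product being over the weights of $H^0(\mathcal End\,\cF\otimes\cL)$. By properness, every coefficient of $\Delta Z_k^+$ is a Laurent polynomial in the $v_c^{1/2}$. Lemma \ref{separate}, applied to an order and to its reverse, confines the exponents to a finite set independent of the power of $q$.

Now group the terms of $Z_k^+$ by the set $J$ of summands with $\cK_c=0$, so that $|J|=k$. Apply Lemma \ref{local} at both fixed points, with $a_c=v_c\cF_{c,p}$ for $c\notin J$ and $b_c=v_c\cF_{c,p}/h_p$ for $c\in J$. This gives the first of the formulas
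\[
Z_k^+/\Theta_r=\sum_J\sum_{\cU_c\supset\cF_c}\mu\Big(\sum_{c\in J}v_c\,\cU_c\Big),\qquad
Z_k^-=\sum_J\sum_{\cU_c\subset\cF_c\cL}\mu\Big(\sum_{c\in J}v_c\,\cU_c\Big),
\]
and the second holds by definition. Multiply both by $\Delta$ and expand in the $v_c$. By Lemmas \ref{separate} and \ref{abelian}, corresponding coefficients are expansions of the same rational function, with special poles. By the previous paragraph, only finitely many of these functions are nonzero.
\end{proof}

\subsection{Reflections: Round Three}\label{sec:three}

Torsion summands arise as residues of the identity for vector bundles.

\begin{lemma}\label{torsion}
Lemma \ref{bundle} holds for every $\cF$.
\end{lemma}

\begin{proof}
Suppose that $m$ of the $\cB_c$ are nonzero. Take new variables $v'_c$, and put
\[
\cA=\bigoplus v_c\cA_c,\qquad\cB=\bigoplus v'_c\cB_c,\qquad\tilde\cF=\cA\oplus\cB\cL.
\]
Apply Lemma \ref{bundle} to $\tilde\cF$, which has rank $N+2m$, with $k+m$ in place of $k$. The number $r$ is unchanged, and the resulting denominator does not involve $v$ or $v'$. Multiply the identity by
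\[
\ah\big(-\chi(\cB,\cA)-\chi(\cA,\cB\cL)\big),
\]
which has a simple zero along each divisor $v'_c=v_c$. We claim that we may then set $v'=v$ term by term.

By \eqref{sym}, the terms on both sides are indexed by subsheaves $\tilde\cK\subset\tilde\cF$ and involve the character $T(\tilde\cF,\tilde\cF/\tilde\cK)$. Write the components of $\tilde\cK$ as $\cA'_c\subset\cA_c$ and $\cB'_c\cL\subset\cB_c\cL$. A weight which becomes trivial at $v'=v$ is free of $h$. It must therefore come from
\[
(v_c/v'_c)\,\chi(\cB_c-\cB'_c,\cA'_c)
\]
for some $c$. For nonzero invariant subsheaves $\cU,\cU'\subset\cA_c$, the multiplicity of the trivial weight in $\chi(\cU,\cU')$ is one less than the number of fixed points near which $\cU\subset\cU'$. So a term has at most a simple pole along $v'_c=v_c$, and it has one exactly when $\cB'_c=0$ and $\cB_c\subset\cA'_c$. This proves the claim. The surviving terms are those with $\cB\subset\tilde\cK\subset\cA$, and they correspond to the subsheaves $\cK=\tilde\cK/\cB$ of $\cF$.

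For these terms, $\tilde\cF-\tilde\cK=(\cF-\cK)+\cB\cL$ and $\tilde\cK\cL=\cK\cL+\cB\cL$. Moreover, for any $\cV$,
\[
T(\tilde\cF,\cV+\cB\cL)=T(\cF,\cV)+\chi(\cB,\cA)+\chi(\cA,\cB\cL).
\]
The limit is thus the identity for $\cF$, multiplied by $q^{\deg\cB\cL}\det\chi(\cB\cL\cG)^{1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{master}]
We now know that $Z_k^+$ is rational with special poles. It remains to bound their orders and positions independently of $\cF$.

Apply Lemma \ref{separate} directly to $Z_k^+$, with the nonzero $\cK_c$ of rank one as the variable bundles. By \eqref{sym} and Lemma \ref{abelian}, each coefficient in the $v_c$ is a combination of products of $N-k$ rescaled functions $f_e$, with Laurent polynomial coefficients. These functions have simple poles. Since special values do not involve the $v_c$, every finite nonzero pole of $Z_k^+$ has order at most $N$.

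To locate the poles, let $\nu$ be the valuation of the coefficient field defined by an injective homomorphism from the monomials, including the $v_c$, to $\mathbb R$. The valuation of \eqref{pair} has absolute value at most $|\nu(\kappa)|/2$. Every quotient in $Z_k^+$ is obtained from one of finitely many by adding strings $V^+$, at $0$ and at $\infty$, in the $N-k$ moving summands.

In \eqref{half}, write $W=W'+W''$, where $W''$ comes from the torsion summands and $W'$ from the others. The character $W''$ is divisible by $1-t$, and $(1-t)V^+$ has at most $2N$ terms. Hence $\bar W''V^+$ has a number of terms bounded independently of the lengths of the strings. The rest of $P$ is $V^+$ times a signed sum of $N$ monomials. Therefore the coefficient of $q^m$ in $Z_k^+$ has valuation at least $-mC(\nu)-O(1)$, where
\[
C(\nu)=\max_{p}\big(N|\nu(\kappa_p)|/2+|\nu(g_p)|\big).
\]
Only the $O(1)$ depends on $\cF$. Every pole $\xi$ consequently satisfies $\nu(\xi)\leq C(\nu)$. As this holds for all $\nu$, the pole lies in a finite set of special values depending only on $N,\cL,\cG$.

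We can thus choose one $D$ which makes $DZ_k^+/\Theta_r$ a Laurent polynomial for every $\cF$, and Lemma \ref{torsion} gives the identity. If $k=0$, then $Z_k^-$ is a finite sum, so $D$ can be canceled in the field of Laurent series.
\end{proof}

\subsection{Proof of Theorem 1'}\label{sec:prime}

Fix $B$ and a color $i$. For a class $\cV$ on $\PP^1$, let $\iota\cV$ be the pushforward to $\X$ of $\cV\otimes N_2^{-i}$. For a class $E$ on $\X$, let $\rho(E)\otimes N_2^{-i}$ be the part of color $i$ of its derived restriction to $B$. Adjunction and the Koszul resolution give
\begin{equation}\label{adj}
\chi(E,\iota\cV)=\chi(\rho E,\cV),\qquad\chi(\iota\cV,E)=\chi(\cV,\rho(E)\cL),\qquad\rho\iota\cV=\cV+\cV\cL^{-1}.
\end{equation}
It follows that
\[
\sigma_i(E):=E-\iota\rho(E)
\]
is an isometry of the equivariant $K$-group. It commutes with tensoring by line bundles from $X$, so $w_{\sigma_i\cP}(\sigma_iI)=w_\cP(I)$.

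Group the fixed ideals into \textit{families}, where two ideals lie in the same family if they differ only in the cells of color $i$ along $B$. Put $\pi=\infty$ outside $\N^2$. Within a family, the height of a cell $c=(a,b)$ of color $i$ is constrained at each end of $B$ only by
\[
\lo(c):=\max\{\pi(a+1,b),\pi(a,b+1)\}\leq\pi(c)\leq\min\{\pi(a-1,b),\pi(a,b-1)\}=:\hi(c).
\]
In addition, it is infinite at both ends or at neither. The two bounds agree for all but finitely many cells.

Let $I^{\max}$ and $I^{\min}$ be the largest and smallest ideals of the family. Then $I^{\max}/I^{\min}=\iota\cF$, where $\cF=\bigoplus_c\cF_c$ is as in Section \ref{sec:master}, with all $v_c=1$. The members of the family are the kernels of the maps $I^{\max}\to\iota\cV$, for $\cV$ an invariant quotient of $\cF$. The summands of rank one correspond to the addable and removable cells of color $i$ of the leg. Hence $N-2\rk\cV=r_i$.

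We claim that $\rho(I^{\max})=\cF$. It suffices to check this at the two fixed points. The coefficient of $x_1^ax_2^b$ in the restriction of an ideal is
\[
x_3^{\pi(a,b)}-x_3^{\pi(a-1,b)}-x_3^{\pi(a,b-1)}+x_3^{\pi(a-1,b-1)},\qquad x_3^\infty:=0.
\]
If $\pi=\lo$ on all cells of color $i$, this equals $x_3^{\lo(c)}-x_3^{\hi(c)}$ for such a cell, as required.

Write $\cP=\cP_\bc$ and $\cG=\rho(\cP)^\vee\otimes(K_1-K_2)$. The class $\rho(\cP)$ has rank $r\equiv N \pmod 2$, and $K_X$ has degree $-\ell-2$ on the line, so condition (iii) holds. By \eqref{adj}, for a class $\cV$ of rank $k$ and $E=I^{\max}-\iota\cV$,
\[
w_\cP(E)\,\bq^{[\cP]-[E]}=w_\cP(I^{\max})\,\bq^{[\cP]-[I^{\max}]+k[\iota\cO]}\cdot\mu(\cV)\big|_{q=q_i}.
\]
Up to the prefactor on the right, the family therefore contributes $Z_k^+$ to $\KDT_{\bc,\bd}$. Equation \eqref{adj} also gives
\[
\sigma_i\big(I^{\max}-\iota(\cK\cL)\big)=I^{\max}-\iota(\cF/\cK).
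\]
For $\rk\cK=k$, the right side runs over the members of the family of type $(\mathsf s_i\bc,\bd)$. In particular, $\sigma_i\cP_\bc=\cP_{\mathsf s_i\bc}$. So, up to the same prefactor, the family contributes $Z_k^-$ to $\sigma_i^{-1}\KDT_{\mathsf s_i\bc,\bd}$.

We may set $v_c=1$ in Proposition \ref{master} provided that no $T_{cc'}$ with $c\neq c'$ has a trivial weight. By \eqref{sym}, it is enough to check this for quotients. Comparing the exponents of $x_1$ and $x_2$ leaves only the term $\chi(\cV_c,\cK_{c'}\cL)$ with $c'=c+(1,1)$ and $\cF_c\neq0$. In that case $\hi(c')\leq\lo(c)<\infty$. Thus $\cK_{c'}$ is torsion, and each end contributes only negative powers of its coordinate $x_3$.

There are finitely many legs with a given core and weight, so $N$ is bounded. One $D$ therefore serves all families, and summing over them proves the identity with $\Theta=\Theta_r$. Finally, a leg of weight at most $r$ has no removable cell of color $i$. In that case $k=0$ and $D=1$.\qed

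\subsection{Large Cores}\label{sec:large}

Choose a line bundle $M=\cO(-\sum m_jE_j)$ which is ample over $X$. The sum includes the exceptional divisors over all singular lines.

\begin{lemma}\label{large}
Fix $\bd$ and $\gamma\in\Lambda$. For $m\gg0$ we have $\Phi(M^m)=\cP_\bc$ for some $\bc$, and $\cJ\mapsto\Phi(\cJ\otimes M^m)$ is a bijection between
\begin{enumerate}[(i)]
\item the fixed ideals $\cJ$ of $Y$ of degree $\bd$ with $[\cO/\cJ]=\gamma$, and
\item the fixed ideals $I$ of $\X$ of type $(\bc,\bd)$ with $[\cP_\bc]-[I]=\gamma\otimes M^m$.
\end{enumerate}
Moreover, $w_{\cP_\bc}(I)=w_\cO(\cJ)$.
\end{lemma}

\begin{proof}
We begin on the minimal resolution $S$ of $\C^2/\Z_n$. A nonzero monomial ideal of $\C[x_1,x_2]$ has the form $x_1^ax_2^bI_\lambda$ for a partition $\lambda$. Put $\cJ=\Phi^{-1}(x_1^ax_2^bI_\lambda)\otimes M^{-m}$. Away from the exceptional curves, $\cJ$ agrees with the ideal $\cN$ of the proper transform of $\{x_1^ax_2^b=0\}$. As a compactly supported class, we can therefore write
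\[
[\cN]-[\cJ]=[\cN]-[\cN(-Z)]+k[\mathrm{pt}]
\]
for an exceptional divisor $Z$ and an integer $k$. Compute the rank of $\chi(\cO,\cO)-\chi(\cJ,\cJ)$ on both sides of $\Phi$. On $S$ it is $2k$, and on the orbifold it is twice the weight of $\lambda$. So $k$ is the weight of $\lambda$.

The invariants $(a,b,Z,k)$ determine the core of $\lambda$. Hence the number of monomial ideals with these invariants is at most the number of $n$-tuples of partitions of total size $k$. This is also the number of invariant subsheaves of colength $k$ in $\cN(-Z)$. For $m\gg0$, Serre vanishing shows that each of these subsheaves comes from a monomial ideal. We conclude:
\begin{itemize}
\item[$(*)$] Given a finite set of invariants and $m\gg0$, every $\cJ$ with invariants in that set is a subsheaf of colength $k$ in $\cN(-Z)$.
\end{itemize}

We return to $\X$. The set (i) is finite, so Serre vanishing gives an injection from (i) to (ii). The case $\cJ=\cO$ gives $\Phi(M^m)=\cP_\bc$. Weights are preserved because $\Phi(-\otimes M^m)$ is an isometry which is linear over $X$.

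Let $I$ belong to (ii), and put $\cJ=\Phi^{-1}(I)\otimes M^{-m}$. In each stacky chart, slice $I$ by powers of $x_3$ into monomial ideals $I_0\subset I_1\subset\dots\subset I_\infty$. Let $\cJ_j$, $\cN_j$ and $(a_j,b_j,Z_j,k_j)$ be the associated objects and invariants. The invariants of $\cJ_\infty$ are $(0,0,0,d)$, where $d$ is the weight of the leg, so $\cJ_\infty$ is an ideal sheaf by $(*)$.

Choose a divisor $H$ with $H\cdot C_i>d$ for all $i$ and all singular lines. Define
\[
\epsilon_j:=k_j-d-\tfrac12Z_j^2+(c_1(\cN_j)+H)\cdot Z_j.
\]
Let $\cJ'$ be the fixed ideal of $Y$ which has slices $\cN_j\otimes\cJ_\infty$ over the stacky charts and agrees with $I$ elsewhere. Put $\gamma'=[\cO/\cJ']$. Then
\begin{equation}\label{energy}
\chi(\gamma)+H\cdot\gamma=\chi(\gamma')+H\cdot\gamma'+\sum_{\text{charts}}\sum_j\epsilon_j.
\end{equation}
There are finitely many possible cycles for $\cJ'$, so $\chi(\gamma')+H\cdot\gamma'$ is bounded below independently of $m$. The $a_j$ and $b_j$, and the number of slices where they do not both vanish, are bounded in terms of $\bd$. Since the intersection form is negative definite, $\epsilon_j$ is bounded below and has finite sublevel sets as a function of the invariants.

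We claim that $\epsilon_j\geq0$ when $a_j=b_j=0$. If not, then $(*)$ applies to $\cJ_j$, and the inclusion $I_j\subset I_\infty$ gives $\cJ_j\subset\cJ_\infty$. Either $Z_j$ is effective and nonzero, or $Z_j=0$ and $k_j\geq d$. Both cases give $\epsilon_j\geq0$, a contradiction.

Equation \eqref{energy} now bounds every $\epsilon_j$ from above, independently of $m$. So $(*)$ applies to all the slices, and they form an increasing chain of ideals. Hence $\cJ$ is a fixed ideal of $Y$.
\end{proof}

\begin{proof}[Proof of Theorem 1]
For $\gamma\in\Lambda$, the class $\rho(\gamma)$ has rank $\chi(\gamma,\alpha_i)=0$. Thus
\[
\sigma_i\gamma=\gamma-\alpha_i^\vee(\gamma)\,\alpha_i,\qquad\alpha_i^\vee(\gamma):=\deg\rho(\gamma)=-\chi(\gamma,\iota\cO).
\]
For $i\neq0$, the object $\Phi^{-1}(\iota\cO)$ is a line bundle on $E_i$, so $\alpha_i^\vee(\gamma)=-E_i\cdot\gamma$. The sum of the classes $\iota\cO$ over all colors lies in $\Lambda$, so $\sum_i\alpha_i^\vee=0$ on $\Lambda$. The $\sigma_i$ therefore generate the level zero action on $\Lambda$ of the product of the affine Weyl groups. In this action, $\gamma\mapsto\gamma\otimes M=\gamma+(M\cdot\gamma)\delta$ is a translation.

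Repeat a reduced word for this translation to obtain an infinite reduced word $i_1,i_2,\dots$. Put
\[
\Psi_j=\sigma_{i_j}\cdots\sigma_{i_1},\qquad\beta_j=\Psi_{j-1}^{-1}\alpha_{i_j}.
\]
The $\beta_j$ are distinct positive real roots, so $\chi(\beta_j)\geq0$ and $\chi(\beta_j)\to\infty$. Inductively, $\Psi_j\cO=\cP_{\bc(j)}$ for some cores $\bc(j)$, because Theorem 1' applies at the $j$th step with
\[
r=\chi(\Psi_{j-1}\cO,\alpha_{i_j})=\chi(\beta_j).
\]
Let $F^j_\bd=\Psi_j^{-1}\KDT_{\bc(j),\bd}$, an element of $R_j=\Psi_j^{-1}R$. Theorem 1' gives
\begin{equation}\label{step}
D_jF^{j-1}_\bd/\Theta^{(j)}=D_jF^j_\bd,\qquad F_0^{j-1}/\Theta^{(j)}=F_0^j.
\end{equation}
Here $\Theta^{(j)}$ is a series in $\bq^{\beta_j}$, each $D_j$ is admissible, and $D_j=1$ for all $j$ beyond some $j_0$.

Write $F\sim F'$ if $DF=DF'$ for an admissible $D$. By \eqref{step}, the series $F_0^j=1+\cdots$ is supported in the cones of both $R_{j-1}$ and $R_j$, so it has the same inverse in both rings. Hence
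\[
\KDT{}'_\bd(\X)=F^0_\bd/F^0_0\sim F^1_\bd/F^1_0\sim\dots\sim F_\bd^{j_0}/F_0^{j_0}.
\]
The product $\prod_{j>j_0}\Theta^{(j)}$ converges in $R_{j_0}$, so $F_\bd^j$ converges to $F^{j_0}_\bd/\prod_{j>j_0}\Theta^{(j)}$.

We compute this limit along the values of $j$ for which $\Psi_j$ acts on $\Lambda$ as $-\otimes M^m$. For these, $\Psi_j\cO$ and $\Phi(M^m)$ have the same pairings $r_i$ with the $\alpha_i$, so they have the same cores. Lemma \ref{large} then shows that the limit is $\KDT_\bd(Y)$. The same holds for $\bd=0$, and dividing gives
\[
\KDT{}'_\bd(\X)\sim F_\bd^{j_0}/F_0^{j_0}=\KDT{}'_\bd(Y).
\]

Finally, apply Theorem 1' with $\bc=\emptyset$ and $i\neq0$. Then $r=0$ and $\mathsf s_i\bc=\bc$, so $\KDT{}'_\bd(\X)$ is invariant up to $\sim$ under the finite Weyl groups. If $w_0$ is the product of their longest elements, we may enlarge $D$ so that
\[
D\cdot\KDT{}'_\bd(Y)=D\cdot w_0\KDT{}'_\bd(Y).
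\]
Modulo $\delta$, the left side is supported in finitely many translates of the cone of effective exceptional curves. The right side is supported in finitely many translates of the opposite cone. The support is therefore finite modulo $\delta$.
\end{proof}

\begin{remark}
Every core is reached from $\emptyset$ by steps to which Theorem 1' applies. So all of the series $\KDT_{\bc,\bd}$, and not only the multi-regular ones, are determined by the DT theory of $Y$.
\end{remark}

\section{Proof of Theorem 2}\label{sec:thm2}

\subsection{Vertices}

Let $\cS=[\C^2/\Z_n]$, with additive tangent weights $t_1,t_2$, and let $S$ be its resolution. Put $w_j=(n-j)t_1-jt_2$. The fixed points $p_0,\dots,p_{n-1}$ of $S$ have tangent weights $w_j$ and $-w_{j+1}$, and $C_j$ joins $p_{j-1}$ to $p_j$. Write
\[
\tau=\sum_{j=1}^{n-1}\log(\lambda_0\cdots\lambda_{j-1})\,[C_j],\qquad\sum_{j=0}^{n-1}\log\lambda_j=0.
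\]
In these coordinates, \eqref{tau} reads
\[
\log\lambda_j=\frac{\pi\ii\,(n-1-2j)}{n}-\frac1n\sum_k\zeta^{(2j+1)k}s_k.
\]
We continue functions of $\tau$ from the region $|\lambda_0|\gg\dots\gg|\lambda_{n-1}|$ to the point $s=0$, keeping the arguments of the $\lambda_j$ fixed. We identify the state spaces of $\cS$ and $S$ by the isometry $1\mapsto1$, $\mathbf 1_k\mapsto\partial\tau/\partial s_k$.

We use the following known result.
\begin{itemize}
\item[$(**)$] The equivariant cohomological field theory of $S$ shifted by $\tau$ continues analytically to $\tau(s)$, where it equals that of $\cS$ shifted by $\sum s_k\mathbf 1_k$.
\end{itemize}
In genus zero this is proved in \cite[Appendix A]{CCIT}. The equality of $R$-matrices is proved in \cite{BrCR} (see also \cite{Hu}), and it gives $(**)$ in all genera by \cite{Te}. Taking the product with $\C$ multiplies both theories by the same invertible Hodge class. So $(**)$ is equivalent to the corresponding statement for $S\times\C$ and $\cS\times\C$, with any weight on $\C$.

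For either surface, let
\[
\bS(z)\phi=\phi+\sum_a\Big\langle\!\!\Big\langle\frac{\phi}{z-\psi},\phi_a\Big\rangle\!\!\Big\rangle_0\phi^a
\]
be the fundamental solution. It satisfies $z\partial_a\bS=\phi_a\star\bS$ and $\bS(-z)^*=\bS(z)^{-1}$. Let $\{\mathbf 1^k\}$ be the basis dual to $\{\mathbf 1_k\}$, where $\mathbf 1_0=1$, and let $\langle\,\cdot\,\rangle$ denote the fractional part. For $0\leq r<n$ define
\begin{align*}
\Gamma_r^{\cS}&:=\frac1n\sum_{k=0}^{n-1}\zeta^{2rk}\,\Gamma\big(t_1+\langle k/n\rangle\big)\Gamma\big(t_2+\langle-k/n\rangle\big)\,\mathbf 1^k,\\
\Gamma_r^S&:=e^{2\pi\ii(n-r)t_1}\sum_{j<r}\Gamma(w_j)\Gamma(-w_{j+1})[p_j]+e^{2\pi\ii rt_2}\sum_{j\geq r}\Gamma(w_j)\Gamma(-w_{j+1})[p_j].
\end{align*}
The next lemma is the connection formula of \cite{BrCR}, in the form predicted by \cite{Ir}. We recall its derivation in order to fix the phases.

\begin{lemma}\label{gamma}
After analytic continuation, $\bS^S(-1)\Gamma_r^S=\bS^\cS(-1)\Gamma_r^\cS$.
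\end{lemma}

\begin{proof}
Put $f(x)=\prod_j(1+\lambda_jx)=\sum_ka_kx^k$ and
\[
\Pi=\int_0^\infty\!\!\int_0^\infty e^{-yf(x)}x^{nt_1}y^{t_1+t_2}\,\frac{dx\,dy}{xy}.
\]
Keep two monomials of $f$ in the exponent, expand in the others, and integrate term by term. The mirror theorems for the two surfaces \cite[Appendix A]{CCIT} identify the resulting series as follows. Keeping $1$ and $x^n$ gives $(\bS^\cS(-1)\Gamma_0^\cS,1)$. Keeping $a_jx^j$ and $a_{j+1}x^{j+1}$ gives the $j$th summand of $(\bS^S(-1)\Gamma_0^S,1)$.

The first series is the Taylor expansion of $\Pi$ at $s=0$. The other $n$ series form a basis of solutions of the hypergeometric system satisfied by $\Pi$. If $|\arg\lambda_j|<\pi$ for all $j$, each of them occurs in $\Pi$ with coefficient one. Indeed, for $\operatorname{Re}w_j>0>\operatorname{Re}w_{j+1}$, the leading asymptotics of $\Pi$ come from the region $x\sim1/|\lambda_j|$ and agree with the $j$th series. Since $\Pi$ is analytic along our path, the two pairings with $1$ agree for $r=0$.

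Now multiply every $\lambda_j$ by $\zeta^{2r}$, and subtract $2\pi\ii$ from $\log\lambda_j$ for $j<r$ to return to the principal branch. This replaces $a_k$ by $\zeta^{2rk}a_k$ and leaves the ratios $\lambda_j/\lambda_{j-1}$ unchanged. On $\cS$ it multiplies the $k$th summand by $\zeta^{2rk}$. On $S$ it changes only the factors $e^{-\tau|_{p_j}}$, by the phases in $\Gamma_r^S$. So the pairings with $1$ agree for all $r$. Differentiating in $s_k$ gives the pairings with $\mathbf 1_k$.
\end{proof}

\subsection{Edges}

\begin{lemma}\label{gwcrc}
Each coefficient in $u$ of $GW'_\bd(Y)$ continues analytically to $\tau(s)$, where it equals the corresponding coefficient of $GW'_\bd(\X)$.
\end{lemma}

\begin{proof}
Write both localization formulas \cite{Liu} as sums over the same graphs. An edge is a cover of an invariant line of $X$, and a vertex is a maximal connected subcurve contracted in $X$. Each power of $u$ involves finitely many graphs. A vertex over a singular point contributes a descendant correlator of $\cS\times\C$ or $S\times\C$. It has an insertion $\phi/(z-\psi)$ at each flag, where $z$ is the tangent weight of the coarse edge.

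Pass from descendants to ancestors. A stable vertex is then an integral of the shifted field theory, with insertions $\bS(z)\phi/(z-\bar\psi)$. Vertices of genus zero with one or two flags contribute
\[
z\,(\bS(z)\phi,1)\qquad\text{and}\qquad\frac{(\bS(z)\phi,\bS(z')\phi')}{z+z'}.
\]
By $(**)$, it suffices to show that the tensor attached to each edge is the same for $\X$ and $Y$ after $\bS(z)\otimes\bS(-z)$ is applied. Both tensors are homogeneous of the same degree, so we may take $z=-1$.

A cover $f$ contributes $|\operatorname{Aut}f|^{-1}$, times the inverse Euler class of the moving part of $\chi(f^*T)$, times a class at each end. Up to a common factor from $\C$, that class is $[p_j]$ on $Y$, and it is $\mathbf 1^k$ on $\X$ when the end lies in the $k$th sector. Consider a line bundle summand of $f^*T$ with weights $w,w'$ and ages $a,a'\in[0,1)$ at the two ends. Its cohomology has weights $w+a,w+a+1,\dots,w'-a'$, understood virtually if the range is negative. It therefore contributes
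\begin{equation}\label{edge}
\Gamma(w+a)\big/\Gamma(1+w'-a').
\end{equation}
For the tangent direction, deleting the zero weight replaces the numerator by its residue in $w$.

First suppose that $f$ has degree $d$ over a non-singular line, which leaves a stacky point along the $x_1$-axis. Then $t_1=-d/n$, the sector is $k\equiv d$, and $|\operatorname{Aut}f|=d$ in both theories. On $Y$ the end lies at $p_0$, with tangent weight $w_0=nt_1$. By \eqref{edge}, the factors at this end which differ between the two theories are
\[
n\operatorname*{Res}_{t_1=-d/n}\Gamma_0^\cS\qquad\text{and}\qquad n\operatorname*{Res}_{t_1=-d/n}\Gamma_0^S.
\]
The operators $\bS(-1)$ are regular at a generic point of this divisor, so Lemma \ref{gamma} matches the two vectors. The $x_2$-axis is treated in the same way. If both ends of the line are stacky, we treat them in turn.

Now suppose that $f$ has degree $d$ over a singular line. The tangent direction contributes equally to both theories. The normal weights at the second end are $t'_i=t_i+d\deg N_i$. Put $\theta=d\deg N_1\in\frac1n\Z$, so that $t_1'\equiv t_1+\theta$ and $t_2'\equiv t_2-\theta$ modulo $\Z$. On $Y$ there is one cover for each $p_j$, with $d$ automorphisms. On $\X$ there is one for each pair of sectors with $k+k'\equiv n\theta$, with $nd$ automorphisms.

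Use the pairing at the second end to view the normal part of the edge tensor as an operator $\mathbb E$. The denominators in \eqref{edge} cancel against the components of $\Gamma_r(t')$, and in both theories we obtain
\[
\mathbb E\,\Gamma_r(t')=d^{-1}e^{-2\pi\ii r\theta}\,\Gamma_r(t).
\]
On $\X$ the phase is $\zeta^{-2r(k+k')}$. On $Y$ it comes from the exponentials in $\Gamma_r^S$. The vectors $\Gamma_r$ form a basis, so Lemma \ref{gamma} shows that $\bS_t(-1)\,\mathbb E\,\bS_{t'}(-1)^{-1}$ is the same for $\X$ and $Y$. Since $\bS_{t'}(-1)^{-1}=\bS_{t'}(1)^*$, this is the required equality of tensors.
\end{proof}

\begin{proof}[Proof of Theorem 2]
In Theorem 1, replace each character by the exponential of $\varepsilon$ times its weight, multiply by $\varepsilon^c$, and let $\varepsilon\to0$. We obtain
\[
D\cdot DT'_\bd(\X)=D\cdot DT'_\bd(Y)=:P,
\]
where $D$ is a product of binomials $1-(-1)^{\chi(\beta)}\bq^\beta$ and $P$ involves finitely many curve classes of $Y$.

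Integrals of equivariant classes separate the invariant $1$-cycles of $Y$. The theorem of \cite{MOOP}, which allows all equivariant primary insertions, therefore holds for each such cycle separately. It follows that the coefficient of each curve class in $P$ is rational in $q=\bq^\delta$. Hence $DT'_\bd(\X)$ is an expansion of the rational function $P/D$.

By \eqref{moop} and the divisor equation,
\[
(-\ii u)^c\,GW'_\bd(Y)=(-q)^{-c/2}P/D
\]
after the substitutions $\bq^\gamma=q^{\chi(\gamma)}e^{\tau\cdot\gamma}$ and $q=-e^{\ii u}$. At $u=0$ and $\tau=\tau(0)$, each factor of $D$ equals $1-\zeta^{\pm2m}$ for some $0<m<n$, so it is nonzero. Thus every coefficient in $u$ of the right side continues to a regular function near $\tau(0)$. Lemma \ref{gwcrc} identifies the continuation of the left side with $(-\ii u)^c\,GW'_\bd(\X)$.
\end{proof}

\end{document}
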